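\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathcal H^{n-1}}
\def\C{\mathcal C}
\def\e{\varepsilon}
\def\d{\delta}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\begin{center}{\Large\textbf{Nodal sweepouts and the Weyl constant\\[2pt] of the volume spectrum}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\centerline{\large\textbf{Abstract.}}
We prove that nodal sets of sums of Laplace eigenfunctions do not give asymptotically optimal sweepouts on any compact Riemannian manifold of dimension $n\ge3$. We also determine the constant in the Weyl law for the volume spectrum up to a factor $\sqrt{\pi/2}+o(1)$ as $n\to\infty$: it grows like $\sqrt n$. The efficient sweepouts come from a random space of trigonometric polynomials, by gluing a grid of small measure around the places where the nodal sets cannot be controlled.

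\section{Introduction}

Many min-max problems come with a natural family of competitors, and one would like to know whether this family is the best one. For the Dirichlet energy on a compact Riemannian manifold $M^n$, the best families are the spans of the first eigenfunctions $\phi_0,\dots,\phi_p$ of the Laplacian. Gromov \cite{Gr88,Gr03} proposed to study the same problem for the area of hypersurfaces. The $p$-width $\omega_p(M)$ is the infimum, over all topologically nontrivial $p$-parameter families of hypersurfaces, of the largest area in the family. Such families are called $p$-sweepouts; see Definition \ref{width}.

Gromov and Guth \cite{Gu} showed that $\omega_p(M)$ has order $p^{1/n}$. Liokumovich, Marques and Neves \cite{LMN} then proved the Weyl law
\begin{equation}\label{weyl}
\lim_{p\to\infty}p^{-1/n}\omega_p(M)=a_n\vol(M)^{\frac{n-1}n},
\end{equation}
where $a_n>0$ depends only on the dimension $n$ of $M$. It has since been extended to higher codimension (cf.\ \cite{GL,Sta,W}). The proof of (\ref{weyl}) does not give the value of $a_n$, and to compute it is the first open question in \cite[Section 1.5]{LMN}.

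The natural competitors here are nodal sets.

\begin{defn}
The nodal width $\Theta_p(M)$ is the supremum of the perimeter of $\{f>0\}$ in the interior of $M$, over all nonzero $f$ in the span of $\phi_0,\dots,\phi_p$. If $M$ has a boundary, we take either Dirichlet or Neumann eigenfunctions. The nodal sweepouts of $M$ are asymptotically optimal if $\Theta_p(M)/\omega_p(M)\to1$.
\end{defn}

The question whether nodal sweepouts are asymptotically optimal goes back to Marques and Neves \cite{MN}. Those of the round sphere and of the flat disc are proposed in \cite[Section 1.5]{LMN} as candidates for computing $a_n$. Let $v_n$ be the volume of the unit ball of $\R^n$. On the round sphere, Crofton's formula gives
\begin{equation}\label{bn}
a_n\le b_n:=\frac{n\,v_n^{(n-1)/n}}{v_{n-1}}\sim\frac n{\sqrt e},
\end{equation}
with equality exactly when the nodal sweepouts of $S^n$ are asymptotically optimal. Chodosh and Mantoulidis \cite{CM} proved that this is the case for $n=2$, so that $a_2=b_2=\sqrt\pi$. For recent work on flat two-dimensional tori see \cite{Sun}, and on nodal sets in min-max theory see \cite{Ta}. For $n\ge3$ the constant is unknown (cf.\ \cite{GL}). The best earlier bounds that we know are (\ref{bn}) and a lower bound of order $1$, which comes from bisecting disjoint cubes.

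In this article we answer the question on nodal sweepouts for every manifold of dimension at least three, and we find the order of growth of $a_n$.

\begin{thm}\label{A}
For every $n\ge3$ we have $a_n<b_n$. Moreover, for every compact connected Riemannian manifold $M$ of dimension $n\ge3$,
\[
\liminf_{p\to\infty}\frac{\Theta_p(M)}{\omega_p(M)}\ge\frac{b_n}{a_n}>1 .
\]
As $n\to\infty$, $b_n/a_n\ge(1-o(1))\sqrt n$.
\end{thm}

\begin{thm}\label{B}
For every $n\ge2$, $a_n\ge2v_n^{-1/n}$. As $n\to\infty$, $a_n\le(\sqrt{2\pi}+o(1))\,v_n^{-1/n}$. In particular,
\[
0.483\ldots=\sqrt{\frac2{\pi e}}\le\liminf_{n\to\infty}\frac{a_n}{\sqrt n}\le\limsup_{n\to\infty}\frac{a_n}{\sqrt n}\le\frac1{\sqrt e}=0.606\ldots
\]
\end{thm}

We do not obtain the exact value of $a_n$ for any $n\ge3$.

Let us explain the upper bound in Theorem \ref{B}. In high dimension, the nodal set of a typical sum of eigenfunctions is about $\sqrt n$ times smaller than the largest one. Also, dividing $p$ by a power of $n$ hardly changes $p^{1/n}$. So we pass to a random subspace, as in Milman's proof of Dvoretzky's theorem (cf.\ \cite{MS}). Every function in this subspace is typical outside a set of small volume. But the exceptional set depends on the function, and its small volume does not by itself bound the nodal area inside it.

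Here we use the idea by which Liang \cite{Li} proved that limits of topological minimal sets are minimal. She adds a piece of grid of small measure, which blocks the local homology that cannot be controlled and allows different sets to be welded together. We add the faces of the exceptional cubes of a fine grid, and erase the nodal set inside these cubes. It is enough to do this for finitely many functions. The resulting sets are then welded, one cube at a time, into a continuous family. Related devices are Almgren's interpolation \cite{Al}, Guth's bend-and-cancel construction \cite{Gu}, and the stable and unstable regions of Nazarov and Sodin \cite{NS}. See Section 3.

The other two parts use different methods. The lower bound, in Section 4, compares $\omega_p$ with the min-max values of a phase transition energy, as in Gaspar--Guaraco \cite{GG} and Dey \cite{Dey}. We observe that Modica's inequality makes these values monotone in the thickness of the interface. In Section 5 we treat all dimensions $n\ge3$, using trigonometric polynomials whose frequencies fill a cross-polytope or an icosahedron.

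\section{Preliminaries}

\subsection{Notation and definitions}

For a function $f$, $Z_f$ is its zero set. The norm of a tensor is its Hilbert--Schmidt norm. We write $s_+=\max(s,0)$. The eigenvalue of $\phi_p$ is $\lambda_p$, and the classical Weyl law says that
\begin{equation}\label{cw}
\sqrt{\lambda_p}\sim2\pi\Big(\frac p{v_n\vol(M)}\Big)^{1/n}.
\end{equation}
Let $m_n$ be the mean of $|\theta_1|$ over $\theta\in S^{n-1}$. Then
\begin{equation}\label{consts}
m_n=\frac{2v_{n-1}}{nv_n}\sim\sqrt{\frac2{\pi n}},\qquad b_n=\frac{2v_n^{-1/n}}{m_n},\qquad v_n^{-1/n}\sim\sqrt{\frac n{2\pi e}}.
\end{equation}

Let $M$ be compact and connected, of dimension $n\ge2$, with smooth and possibly empty boundary. Let $\C(M)$ be the set of $\chi\in BV(M)$ with values $\pm1$, with the $L^1$ topology. We denote by $J_\chi$ the reduced boundary of $\{\chi=1\}$ in the interior of $M$, by $\nu$ its unit normal, and we set $P(\chi)=\H(J_\chi)$. For the standard facts on sets of finite perimeter, see \cite{Mag}.

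The quotient $\C(M)/\pm1$ is the space of relative mod 2 boundaries with the flat topology. The mass of $\pm\chi$ is $P(\chi)$, and the mass distance between $\pm\chi$ and $\pm\chi'$ is $P(\chi\chi')$.

\begin{defn}\label{width}
Let $X$ be a finite complex and $\Phi:X\to\C(M)/\pm1$ a continuous map. Let $w\in H^1(X;\Z_2)$ be the class of the double cover $\widetilde X=\{(x,\chi):\Phi(x)=\pm\chi\}$. We call $\Phi$ a $p$-sweepout if $w^p\ne0$ and $\Phi$ has no concentration of mass, that is,
\[
\lim_{r\to0}\ \sup_{x\in X,\,y\in M}\H(J_{\Phi(x)}\cap B(y,r))=0 .
\]
The $p$-width is $\omega_p(M)=\inf_\Phi\sup_xP(\Phi(x))$, where $\Phi$ runs over all $p$-sweepouts.
\end{defn}

\begin{rem}\label{BU}
An odd continuous map $S^p\to\C(M)$ with no concentration of mass defines a $p$-sweepout on $\R P^p$. Conversely, if $\Phi$ is a $p$-sweepout, then every odd continuous map $\widetilde X\to\R^p$ has a zero. Otherwise $w$ would be pulled back from $\R P^{p-1}$.
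\end{rem}

\subsection{Known results}

\begin{thm}[\cite{LMN}, Theorem 1.1 and Corollary 2.13]\label{LMN}
The Weyl law (\ref{weyl}) holds for every such $M$. The value of $\omega_p(M)$ does not change if we only use $p$-sweepouts that are continuous for the mass distance.
\end{thm}

\begin{thm}[L\'evy's inequality, cf.\ \cite{MS}]\label{levy}
There is an absolute constant $c_0>0$ such that, if $F$ is $\ell$-Lipschitz on $S^{D-1}$ and has mean $\mathbb EF$, then the set $\{F>\mathbb EF+\ell s\}$ has normalized measure at most $2e^{-c_0Ds^2}$, for all $s>0$.
\end{thm}

\begin{thm}[Modica \cite{Mo}]\label{modica}
Let $W\ge0$ be smooth, and let $u$ be a smooth bounded solution of $\Delta u=W'(u)$ on $\R^n$. Then $|\nabla u|^2\le2W(u)$.
\end{thm}

\begin{thm}[Deformation lemma, cf.\ \cite{Str}, Section II.3]\label{defo}
Let $E$ be an even $C^1$ functional on a Hilbert space that satisfies the Palais--Smale condition. Let $U$ be a symmetric open set containing all critical points at level $c$. Then there are $\kappa>0$ and an odd continuous map $\Psi$ of the space to itself such that $E\circ\Psi\le E$ and
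$\Psi(\{E<c+\kappa\})\subset\{E<c-\kappa\}\cup U$.
\end{thm}

\begin{thm}[Szarek \cite{Sz}]\label{szarek}
For every $\zeta\in\R^n$, the mean of $|\epsilon\cdot\zeta|$ over $\epsilon\in\{\pm1\}^n$ is at least $|\zeta|/\sqrt2$.
\end{thm}

\section{The construction of sweepouts}

In this section we prove the upper bound of Theorem \ref{B}, in the following form.

\begin{thm}\label{upper}
There are absolute constants $C$ and $n_0$ such that for $n\ge n_0$,
\[
a_n\le n^{51/n}\Big(\sqrt{2\pi}+\frac Cn\Big)v_n^{-1/n}.
\]
\end{thm}

Throughout the section, $C$ denotes an absolute constant, $n$ is large, and $L$ is an integer which is large depending on $n$. We work on the torus $T=\R^n/L\Z^n$, and $\langle u\rangle$ is the mean of $u$ over $T$.

Let $V$ be the space of real trigonometric polynomials $\sum c_\xi e^{i\xi\cdot y}$ with $\xi\in\frac{2\pi}L\Z^n$ and $|\xi|\le1$. Its norm is $\|f\|=\langle f^2\rangle^{1/2}$, and its dimension is
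\begin{equation}\label{dim}
D\sim v_n(L/2\pi)^n\qquad(L\to\infty).
\end{equation}
By Parseval's identity,
\begin{equation}\label{bern}
\langle|\nabla^jf|^2\rangle\le\|f\|^2\qquad\text{for }f\in V,\ j\ge0 .
\end{equation}

Set $\d=n^{-5}$ and $k(s)=\d^{-1}(1-|s|/\d)_+$, so that $\int k=1$. For $\zeta\in\R^n$, let $\rho(\zeta)$ be the distance from $\zeta$ to the union of the coordinate axes. Define
\[
F_1(f)=\langle k(f)|\nabla f|\rangle,\quad F_2(f)=\langle(3-4\rho(\nabla f))_+\rangle,\quad F_3(f)=\langle(2-|f|/\d)_+\rangle .
\]

\begin{lem}\label{dvo}
There is a subspace of $V$ of dimension $p+1=\lfloor n^{-51}D\rfloor$ such that every $f$ in its unit sphere $S$ satisfies
\begin{equation}\label{typ}
F_1(f)\le\frac1{\sqrt{2\pi}}+\frac1n,\qquad F_2(f)\le n^{-6},\qquad F_3(f)\le3\d .
\end{equation}
\end{lem}

\begin{proof}
Fix $y\in T$. The set of frequencies is invariant under changes of sign of the coordinates. So the linear forms $f(y),\partial_1f(y),\dots,\partial_nf(y)$ are mutually orthogonal on $V$. Their squared norms are $D$ and $\sum_\xi\xi_i^2\sim D/(n+2)$.

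Let $f$ be uniformly distributed on the unit sphere of $V$. Then the law of $(f(y),\nabla f(y))$ does not depend on $y$. As $L\to\infty$ it converges, with bounded second moments, to the law of $(g_0,g/\sqrt{n+2})$, where $(g_0,g)$ is a standard Gaussian vector in $\R\times\R^n$. The density of $g_0$ is at most $1/\sqrt{2\pi}$, and $\mathbb E|g|\le\sqrt n$. Hence
\[
\lim_L\mathbb EF_1\le\frac1{\sqrt{2\pi}},\qquad\lim_L\mathbb EF_3\le\frac{4\d}{\sqrt{2\pi}}<2\d,
\]
and, for an absolute constant $c>0$,
\[
\lim_L\mathbb EF_2\le3n\,\mathbb P\Big(g_1^2+\dots+g_{n-1}^2\le\tfrac9{16}(n+2)\Big)\le3ne^{-cn}.
\]

By (\ref{bern}) and the Cauchy--Schwarz inequality, $F_1,F_2,F_3$ are Lipschitz on the unit sphere of $V$, with constants $\d^{-2}+\d^{-1}$, $4$ and $\d^{-1}$. All three are at most $\ell=2n^{10}$.

Set $\gamma=n^{-17}$. In the unit sphere of a fixed subspace of dimension $\lfloor\gamma^3D\rfloor$, take a $\gamma$-net with at most $(3/\gamma)^{\gamma^3D}$ points. Apply a random orthogonal transformation of $V$. By Theorem \ref{levy}, the probability that $F_i>\mathbb EF_i+\ell\gamma$ for some $i$ at some point of the net is at most
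\[
6\exp\big(\gamma^3D\log(3/\gamma)-c_0\gamma^2D\big).
\]
This is less than $1$ for large $n$ and $L$. So for one of the rotated subspaces, $F_i\le\mathbb EF_i+2\ell\gamma=\mathbb EF_i+4n^{-7}$ on the whole unit sphere. This gives (\ref{typ}).
\end{proof}

We fix this sphere $S$. The nondegenerate part of each nodal set already has the expected area.

\begin{lem}\label{nondeg}
For every $f\in S$,
\[
\H\big(Z_f\cap\{|\nabla f|>\tfrac14\}\big)\le\Big(\frac1{\sqrt{2\pi}}+\frac Cn\Big)L^n .
\]
\end{lem}

\begin{proof}
Let $Y=\nabla f/\sqrt{|\nabla f|^2+n^{-2}}$. Then $\dv Y=\operatorname{tr}(B\nabla^2f)$ for a symmetric matrix $B$ with eigenvalues in $[0,n]$, so $|\dv Y|\le n^{3/2}|\nabla^2f|$.

Let $K(s)=\int_{-\infty}^sk$. Since $f$ is analytic and nonzero, $\{f>0\}$ has finite perimeter. The inner normal is $\nabla f/|\nabla f|$ where $\nabla f\ne0$, and $Y=0$ where $\nabla f=0$. The divergence theorem therefore gives
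\[
\int_{Z_f}|Y|\,d\H=\int_Tk(f)\,\nabla f\cdot Y+\int_T\big(K(f)-1_{\{f>0\}}\big)\dv Y .
\]
The first term on the right is at most $F_1(f)L^n$. In the second, the bracket is at most $1$ in absolute value. It vanishes outside $\{|f|<\d\}$, whose volume is at most $F_3(f)L^n$. By (\ref{bern}) and (\ref{typ}), the second term is at most $n^{3/2}\sqrt{3\d}\,L^n=\sqrt3\,L^n/n$. Finally, $|Y|\ge(1+16n^{-2})^{-1/2}$ where $|\nabla f|>\frac14$.
\end{proof}

Now set $h=n^{-4}$, and divide $T$ into closed cubes $Q_1,\dots,Q_N$ of side $h$. We say that a cube $Q$ is \emph{good} for $f\in S$ if
\begin{equation}\label{good}
\rho(\nabla f)>\tfrac14\quad\text{and}\quad|\nabla^2f|<n^3/100\qquad\text{everywhere on }Q .
\end{equation}
Otherwise $Q$ is \emph{bad} for $f$. Let $\mathcal B(f)$ be the set of bad cubes. Note that $\mathcal B(-f)=\mathcal B(f)$. The grid that we will glue is the union of the boundaries of the bad cubes. The next lemma says that its measure is small.

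\begin{lem}\label{grid}
Let $f\in S$. Then

$1^\circ$ $2nh^{n-1}\,\#\mathcal B(f)\le CL^n/n$;

$2^\circ$ if $Q$ is good for $f$, then $\H(Z_f\cap Q)\le2\sqrt n\,h^{n-1}$ and $\H(Z_f\cap\partial Q)=0$.
\end{lem}

\begin{proof}
Let $f^*(y)$ be the maximum of $|\nabla^2f|$ on $\overline B(y,\sqrt n\,h)$. By Taylor's formula,
\[
f^*(y)\le\sum_{j\ge0}\frac{(\sqrt n\,h)^j}{j!}|\nabla^{j+2}f(y)|,
\]
so $\langle(f^*)^2\rangle\le e^{2\sqrt nh}\le2$ by (\ref{bern}). The cubes on which the second condition in (\ref{good}) fails are contained in $\{f^*\ge n^3/100\}$. Hence their total volume is at most $Cn^{-6}L^n$.

On any other cube, the oscillation of $\nabla f$ is at most $\sqrt n\,h\,n^3/100=1/(100\sqrt n)$. If such a cube is bad, then $\rho(\nabla f)\le\frac12$ on all of it. So these bad cubes have total volume at most $F_2(f)L^n\le n^{-6}L^n$. Thus $h^n\#\mathcal B(f)\le Cn^{-6}L^n$, which is $1^\circ$.

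Let $Q$ be good, and let $G>\frac14$ be the value of $|\nabla f|$ at its center. Choose $i$ such that $|\partial_if|\ge G/\sqrt n$ there. The oscillation of $\nabla f$ is at most $G/(25\sqrt n)$, so $0<|\nabla f|\le2\sqrt n\,|\partial_if|$ on $Q$. Hence $Z_f\cap Q$ is a graph over part of a face, with area element at most $2\sqrt n$. Since $\rho(\nabla f)>0$, the restriction of $f$ to each face of $Q$ has no critical point. This proves $2^\circ$.
\end{proof}

Next we reduce $S$ to finitely many functions.

\begin{lem}\label{nbd}
For each $f\in S$ there are a neighborhood $U_f$ of $f$ in $S$, and a set $A_f$ with $\H(A_f)\le1$, such that for all $u\in U_f$ and all cubes $Q\notin\mathcal B(f)$:

$1^\circ$ $Q$ is good for $u$;

$2^\circ$ $\H(Z_u\cap Q)\le\H(Z_f\cap Q)+1/N$;

$3^\circ$ $uf>0$ on $\partial Q\setminus A_f$.
\end{lem}

\begin{proof}
There are finitely many cubes, and (\ref{good}) is an open condition. This gives $1^\circ$. Since $\nabla f\ne0$ near $Q$, the implicit function theorem shows that $Z_u$ converges to $Z_f$ in $C^1$ near $Q$ when $u\to f$. As $Q$ is compact, this gives $2^\circ$.

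Let $A_f$ be the set of points on the boundaries of good cubes where $|f|\le\e$. By Lemma \ref{grid}, $\H(A_f)\le1$ if $\e>0$ is small. Then $3^\circ$ holds as soon as $\sup|u-f|<\e$.
\end{proof}

Take a triangulation of $S$ which is invariant under $f\mapsto-f$, and in which no simplex has two opposite vertices. We take it so fine that each simplex lies in one of the sets $U_f$. Order the pairs $\{u,-u\}$ of vertices. This orders the vertices of each simplex. For each vertex $u$ choose a sign $\epsilon_u$, with $\epsilon_{-u}=-\epsilon_u$, and define
\begin{equation}
\chi^u=\begin{cases}\sign u&\text{on the cubes that are good for }u,\\ \epsilon_u&\text{on the cubes that are bad for }u.\end{cases}
\end{equation}
Thus $\chi^{-u}=-\chi^u$. In the bad cubes the nodal set has been erased, and what remains of it is closed up along the grid.

We now weld these finitely many functions. Define $\tau:T\to[0,1]$ almost everywhere, by letting it increase affinely from $(j-1)/N$ to $j/N$ across $Q_j$ in the direction of the first coordinate. Let $x\in S$ lie in a simplex with ordered vertices $u_0,\dots,u_p$, and let $x_0,\dots,x_p$ be its barycentric coordinates. Set $s_{-1}=0$, $s_i=x_0+\dots+x_i$, and
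\begin{equation}\label{weld}
\chi_x=\chi^{u_i}\quad\text{on }R_i=\{s_{i-1}<\tau<s_i\},\qquad0\le i\le p .
\end{equation}
A vertex with $x_i=0$ plays no role in (\ref{weld}), so the definitions agree on common faces of simplices. The volume of $\{s<\tau<s'\}$ is $(s'-s)L^n$, so $x\mapsto\chi_x$ is continuous in $L^1$. It is also odd.

\begin{lem}\label{area}
The family $\chi_x$ has no concentration of mass, and
\[
P(\chi_x)\le\Big(\frac1{\sqrt{2\pi}}+\frac Cn\Big)L^n\qquad\text{for all }x\in S .
\]
\end{lem}

\begin{proof}
Choose $f$ such that $u_0,\dots,u_p\in U_f$. Up to an $\H$-null set, $J_{\chi_x}$ is contained in the union of the following sets:

(a) the grid $\bigcup_{Q\in\mathcal B(f)}\partial Q$;

(b) the set $A_f$;

(c) the walls $\{\tau=s_i\}$, $0\le i<p$, each of area at most $h^{n-1}$;

(d) the sets $Z_{u_i}\cap Q$, where $Q$ is good for $u_i$ and $R_i\cap Q$ has positive volume.

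Indeed, in the interior of a cube, $\chi_x$ is locally constant outside (c) and (d). A face which is not in (a) lies between two cubes that are good for $f$, hence for all the $u_i$. Near an interior point of this face which is not in $A_f$, all the $u_i$ have the sign of $f$. So $\chi_x$ does not jump there.

To estimate (d), consider in each cube the first index $i$ such that $R_i\cap Q$ has positive volume. Every further index in this cube begins at one of the walls (c), so there are at most $p$ further pairs $(Q,i)$ in all. For the first index in a cube $Q\notin\mathcal B(f)$ we use Lemma \ref{nbd}, $2^\circ$. For all other pairs in (d) we use Lemma \ref{grid}, $2^\circ$. Since $Z_f$ has measure zero on the boundaries of the good cubes, the measure of (d) is at most
\[
\H\big(Z_f\cap\{|\nabla f|>\tfrac14\}\big)+1+2\sqrt n\,h^{n-1}\big(\#\mathcal B(f)+p\big).
\]
Adding (a), (b) and (c), and using Lemmas \ref{nondeg} and \ref{grid}, we get
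\[
P(\chi_x)\le\Big(\frac1{\sqrt{2\pi}}+\frac Cn\Big)L^n+2+3\sqrt n\,h^{n-1}p .
\]
For large $L$ we have $p\le D\le L^n$, so the last two terms are at most $CL^n/n$.

Apart from at most $p$ flat walls, $J_{\chi_x}$ lies in a fixed set of finite measure: the faces of all cubes, together with the zero sets of all vertices. Hence there is no concentration of mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
By Remark \ref{BU}, Lemma \ref{area} and scaling,
\[
\omega_p(\R^n/\Z^n)=L^{1-n}\omega_p(T)\le\Big(\frac1{\sqrt{2\pi}}+\frac Cn\Big)L .
\]
By (\ref{dim}), $p^{1/n}\sim n^{-51/n}v_n^{1/n}L/2\pi$. Let $L\to\infty$ and apply (\ref{weyl}).
\end{proof}

\section{No sweepout has much smaller area}

In this section $T=\R^n/\Z^n$, with any $n\ge2$. By (\ref{weyl}) and (\ref{cw}), the next proposition gives $a_n\ge2v_n^{-1/n}$. Together with Theorem \ref{upper} and (\ref{consts}), it completes the proof of Theorem \ref{B}.

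\begin{pro}\label{lower}
For every $p\ge1$, $\ \omega_p(T)\ge\sqrt{\lambda_p}/\pi$.
\end{pro}

Fix $\e>0$. We choose a smooth even function $W\ge0$ with
\begin{equation}\label{W}
W(s)\ge\tfrac12(1-s^2)\text{ for all }s,\qquad W(s)=s^2\text{ for }|s|\ge3,
\end{equation}
and a smooth odd function $q$, constant on some interval $[R,\infty)$, such that $W(q(R))=0$ and
\begin{equation}\label{sigma}
\sigma:=\int_\R\Big(\tfrac12q'^2+W(q)\Big)\le\frac\pi2+\e .
\end{equation}
To find them, let $W_0(s)=\frac12(1-s^2)_+$, and let $q_0=\sin$ on $[-\frac\pi2,\frac\pi2]$, extended by constants. For this pair the integral equals $\pi/2$. Take for $q$ a mollification of $(1+\kappa)q_0$, with $\kappa>0$ small. On $[-2,2]$, take for $W$ a smooth even majorant of $W_0$ which is uniformly close to $W_0$ and vanishes at $\pm(1+\kappa)$.

For $t>0$ and $u\in H^1(T)$, set
\[
E_t(u)=\int_T\Big(\frac{|\nabla u|^2}{2t}+tW(u)\Big).
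\]
Let $\mathcal A$ be the class of compact symmetric sets $A\subset H^1(T)$ such that every odd continuous map $A\to\R^p$ has a zero. It contains $\{0\}$, and it is stable under odd continuous maps. Define
\[
c(t)=\inf_{A\in\mathcal A}\ \max_AE_t .
\]

\begin{lem}\label{mono}
The function $c$ is nondecreasing.
\end{lem}

\begin{proof}
Since $E_{t'}\le\max(t/t',t'/t)E_t$, the function $c$ is locally Lipschitz. Fix $t$. By (\ref{W}), $E_t$ is $C^1$ and coercive. Its derivative is an isomorphism plus a compact map, so it satisfies the Palais--Smale condition. Its critical points solve $\Delta u=t^2W'(u)$. As $W'$ is smooth and Lipschitz, they are smooth. Theorem \ref{modica}, applied to their periodic lifts, shows that
\[
\dot E_t(u):=\int_T\Big(W(u)-\frac{|\nabla u|^2}{2t^2}\Big)
\]
is nonnegative at every critical point.

Let $\alpha>0$. Apply Theorem \ref{defo} to $E_t$ at the level $c(t)$, with $U=\{\dot E_t>-\alpha\}$, to get $\kappa$ and $\Psi$. For small $s>0$, choose $A\in\mathcal A$ with $\max_AE_t\le c(t)+s^2$. On $\Psi(A)$ we have $E_t\le c(t)+s^2$, and hence, uniformly,
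\[
E_{t-s}=E_t-s\dot E_t+O(s^2),\qquad\dot E_t=O(1).
\]
At the points of $\Psi(A)\cap U$ this gives $E_{t-s}\le c(t)+\alpha s+O(s^2)$. At the other points of $\Psi(A)$ it gives $E_{t-s}\le c(t)-\kappa+O(s)$. Since $\Psi(A)\in\mathcal A$, we get $c(t-s)\le c(t)+\alpha s+O(s^2)$. As $\alpha$ is arbitrary, $c'(t)\ge0$ wherever the derivative exists.
\end{proof}

The next lemma is a version of Dey's comparison theorem \cite{Dey}. We include a proof for our potential.

\begin{lem}\label{recov}
$\limsup_{t\to\infty}c(t)\le\sigma\,\omega_p(T)$.
\end{lem}

\begin{proof}
Here constants may depend on $n$, $q$ and $W$, and $t$ is large. Let $\eta$ be a smooth radial probability density on $\R^n$, positive on $B(0,2R)$ and zero elsewhere. Set $\eta_t(y)=t^n\eta(ty)$. The function $\theta(s)=\int\sign(s-y_1)\eta(y)\,dy$ is odd, and $\theta'>0$ on $(-2R,2R)$. So $\psi=q\circ\theta^{-1}$ extends to a smooth odd function on $[-1,1]$, which is constant on $[\theta(R),1]$.

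For $\chi\in\C(T)$, put $z=\chi*\eta_t$ and $u_{\chi,t}=\psi(z)$. Then $|\nabla z|\le Ct$, and
\[
E_t(u_{\chi,t})=t\int_TH(z,\nabla z/t),\qquad H(a,b)=\tfrac12\psi'(a)^2|b|^2+W(\psi(a)).
\]
The function $H$ is smooth, it vanishes for $|a|\ge\theta(R)$, and $H(-a,-b)=H(a,b)$.

We first claim that
\begin{equation}\label{ptw}
\lim_{t\to\infty}E_t(u_{\chi,t})=\sigma P(\chi).
\end{equation}
Let $\beta\ge0$ be continuous, radial, compactly supported, and equal to $1$ on $B(0,2R)$. Set
\[
\mu_t(y)=t^{n-1}\int_{J_\chi}\beta(t(y-y'))\,d\H(y').
\]
If $|z(y)|<\theta(R)$, then both signs of $\chi$ occupy a definite proportion of $B(y,2R/t)$. By the relative isoperimetric inequality, $\mu_t(y)\ge c_1$ for a constant $c_1>0$. So the function $G_t=H(z,\nabla z/t)/\max(\mu_t,c_1)$ is uniformly bounded, and $H(z,\nabla z/t)=G_t\mu_t$. By Fubini's theorem,
\[
E_t(u_{\chi,t})=\int_{J_\chi}\Big(\int_{\R^n}\beta(w)\,G_t(y'+w/t)\,dw\Big)d\H(y').
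\]
At each $y'\in J_\chi$, the blow-ups of $\{\chi=1\}$ and of its perimeter measure converge to a half-space and its perimeter measure. In coordinates where this half-space is $\{w_1>0\}$, the quantity $H(z,\nabla z/t)$ at $y'+w/t$ tends to $(\frac12q'^2+W(q))(w_1)$. Also $\mu_t(y'+w/t)$ tends to $\int\beta(w_1,w')\,dw'$, which is at least $c_1$ wherever the first limit is nonzero. So the inner integral tends to $\sigma$, and (\ref{ptw}) follows by dominated convergence.

Next, let $\chi'\in\C(T)$, $z'=\chi'*\eta_t$ and $\zeta=\chi\chi'$. For almost every $y$, we have $|\chi'-\zeta(y)\chi|=|\zeta-\zeta(y)|$. Hence at $y$,
\[
|z'-\zeta(y)z|+\frac{|\nabla z'-\zeta(y)\nabla z|}t\le C\int_{B(0,2R)}|\zeta(y+w/t)-\zeta(y)|\,dw .
\]
We integrate in $y$ and use the symmetry of $H$. This gives
\begin{equation}\label{equi}
|E_t(u_{\chi,t})-E_t(u_{\chi',t})|\le CP(\chi\chi'),
\end{equation}
with $C$ independent of $t$.

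Now let $\Phi$ be a $p$-sweepout which is continuous for the mass distance. By (\ref{equi}) and compactness, the convergence (\ref{ptw}) is uniform on the image of $\Phi$. The map $\chi\mapsto u_{\chi,t}$ is odd and continuous from $\C(T)$ to $H^1(T)$. So by Remark \ref{BU}, the set $\{u_{\chi,t}:(x,\chi)\in\widetilde X\}$ belongs to $\mathcal A$. Thus $\limsup_{t\to\infty}c(t)\le\sigma\sup_xP(\Phi(x))$, and we conclude by Theorem \ref{LMN}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Take $t=\sqrt{\lambda_p}$. Every $A\in\mathcal A$ contains a function $u$ orthogonal to $\phi_0,\dots,\phi_{p-1}$. For this function $\int|\nabla u|^2\ge t^2\int u^2$, so by (\ref{W}),
\[
E_t(u)\ge\frac t2\int_Tu^2+\frac t2\int_T(1-u^2)=\frac t2 .
\]
Hence $c(t)\ge t/2$. By Lemmas \ref{mono} and \ref{recov}, $t/2\le(\frac\pi2+\e)\,\omega_p(T)$. Let $\e\to0$.
\end{proof}

\section{Nodal sweepouts are not optimal when $n\ge3$}

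In this section we prove Theorem \ref{A}. We first show that the nodal sweepouts of any manifold are asymptotically at least as large as those of the sphere.

\begin{pro}\label{nodal}
For every compact connected $M$ of dimension $n\ge2$,
\[
\liminf_{p\to\infty}p^{-1/n}\Theta_p(M)\ge b_n\vol(M)^{\frac{n-1}n}.
\]
\end{pro}

\begin{proof}
Write $\Lambda=\sqrt{\lambda_p}$. By (\ref{cw}) and (\ref{consts}), we have to show that
\begin{equation}\label{goal}
\liminf_{p\to\infty}\frac{\Theta_p(M)}\Lambda\ge\frac{\vol(M)}{\pi m_n}.
\end{equation}
Fix a small $\e>0$. The mean of $|\xi\cdot\theta|$ over $\xi\in S^{n-1}$ is $m_n|\theta|$. Using Riemann sums, we find pairwise linearly independent vectors $\xi_1,\dots,\xi_l$ such that
\begin{equation}\label{zono}
\s\!\sum_j|\xi_j\cdot\theta|\le(1-\e)|\theta|\ \text{ for all }\theta,\qquad\sum_j|\xi_j|\ge\frac{1-2\e}{m_n}.
\end{equation}
Set $F(y)=\prod_j\cos(\xi_j\cdot y)$. Its frequencies $\sum_j\pm\xi_j$ have length at most $1-\e$.

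Choose finitely many disjoint coordinate cubes in the interior of $M$, in which the metric is $(1+\e/2)$-bi-Lipschitz to the Euclidean one. Let $\Omega$ be their union, and $\Omega'$ the union of slightly smaller cubes. We can arrange that $\vol(\Omega')\ge(1-\e)\vol(M)$. Let $\vartheta$ be smooth, compactly supported in $\Omega$, and equal to $1$ near $\overline{\Omega'}$. Put $u=\vartheta(y)F(\Lambda y)$ in each chart.

\emph{Step 1: approximation by eigenfunctions.} Let $f$ be the orthogonal projection of $u$ on the span of $\phi_0,\dots,\phi_p$. Each frequency $\xi$ of $F$ has Riemannian length $|\xi|_g\le1-\e/2$, and for fixed $j$,
\[
(-\Delta)^j\big(\vartheta e^{i\Lambda\xi\cdot y}\big)=\Lambda^{2j}|\xi|_g^{2j}\,\vartheta e^{i\Lambda\xi\cdot y}+O(\Lambda^{2j-1}).
\]
Therefore
\[
\limsup_p\|u-f\|_{L^2}\le\limsup_p\Lambda^{-2j}\|\Delta^ju\|_{L^2}\le\vol(M)^{1/2}(1-\e/2)^{2j}.
\]
This holds for all $j$, so $\|u-f\|_{L^2}\to0$. The upper density of $\{|F|\le\alpha\}$ in $\R^n$ tends to $0$ with $\alpha$. Hence the function $\chi=2\cdot1_{\{f>0\}}-1$ agrees with $\sign F(\Lambda y)$ near $\overline{\Omega'}$, outside a set whose volume tends to $0$.

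\emph{Step 2: counting changes of sign.} In this step, measures are the Euclidean ones of the charts. Fix a small $s>0$ and a unit vector $\theta$. The set of points $y$ where $\cos(\xi_j\cdot y)$ and $\cos(\xi_j\cdot(y+s\theta))$ have opposite signs is a periodic union of slabs, with density $s|\xi_j\cdot\theta|/\pi$. By linear independence, two of these sets meet in a set of density at most $s^2$. The product $F$ changes sign whenever exactly one factor does. So by Step 1,
\[
\liminf_p\big|\{y\in\Omega':\chi(y+s\theta/\Lambda)\ne\chi(y)\}\big|\ge|\Omega'|\Big(\frac s\pi\sum_j|\xi_j\cdot\theta|-l^2s^2\Big).
\]
The measure on the left is at most $\frac s\Lambda\int_{J_\chi\cap\Omega}|\theta\cdot\nu|\,d\H$. We average in $\theta$ using Fatou's lemma, divide by $sm_n$, and let $s\to0$. By (\ref{zono}) we obtain
\[
\liminf_p\frac{\H(J_\chi\cap\Omega)}\Lambda\ge\frac{|\Omega'|}\pi\sum_j|\xi_j|\ge\frac{(1-2\e)|\Omega'|}{\pi m_n}.
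\]
Returning to the metric of $M$ and letting $\e\to0$ gives (\ref{goal}).
\end{proof}

Theorem \ref{upper} and (\ref{consts}) give $b_n/a_n\ge(1-o(1))\sqrt n$. It remains to show that $a_n<b_n$ for each $n\ge3$. We let the frequencies fill a convex body other than a ball.

\begin{lem}\label{crofton}
Let $K=-K\subset\R^n$ be a convex body with support function $h_K$. Suppose that $w_1,\dots,w_l\in\R^n$ and $\mu>0$ satisfy $\sum_j|w_j\cdot\zeta|\ge\mu|\zeta|$ for all $\zeta$. Then
\[
a_n\le\frac{2\sum_jh_K(w_j)}{\mu\,|K|^{1/n}} .
\]
\end{lem}

\begin{proof}
The real trigonometric polynomials $f=\sum_{\xi\in RK\cap\Z^n}c_\xi e^{2\pi i\xi\cdot y}$ form a space of dimension $p+1\sim R^n|K|$ as $R\to\infty$. Let $f\ne0$ be one of them, and $\chi=\sign f$.

For $w\in\Z^n$, the function $s\mapsto f(y+sw)$ is a $1$-periodic trigonometric polynomial of degree at most $Rh_K(w)$. For almost every $y$ it is nonzero, and then it has at most $2Rh_K(w)$ zeros in $[0,1)$. Averaging over $y\in\R^n/\Z^n$ gives
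\begin{equation}\label{dir}
\int_{J_\chi}|w\cdot\nu|\,d\H\le2Rh_K(w).
\end{equation}
By homogeneity and continuity, (\ref{dir}) holds for all $w\in\R^n$. Hence $\mu P(\chi)\le2R\sum_jh_K(w_j)$.

The same count of zeros on lines parallel to the axes shows that $J_\chi$ has area $O(r^{n-1})$ in balls of radius $r$, uniformly in $f$ for fixed $R$. The map $f\mapsto\sign f$ is odd, and it is continuous in $L^1$ because $Z_f$ has zero volume. So it defines a $p$-sweepout of $\R^n/\Z^n$. Let $R\to\infty$ and apply (\ref{weyl}).
\end{proof}

\begin{rem}
If the $w_j$ are the normals of a polytope $K$, weighted by the areas of its facets, the bound is $n|K|^{(n-1)/n}$ divided by the area of the smallest shadow of $K$. So we are looking for a body all of whose shadows are larger than those of the ball of the same volume. This is a case of Shephard's problem. Ball's bodies with large shadows \cite{Ba} would give the order $\sqrt n$ in this way, but not the constant of Theorem \ref{upper}.
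\end{rem}

\begin{pro}\label{strict}
We have $a_n\le\sqrt2\,(n!)^{1/n}<b_n$ for $n\ge4$, and $a_3<2.44<b_3$.
\end{pro}

\begin{proof}
Let $K=\{\sum_i|\xi_i|\le1\}$, of volume $2^n/n!$, and let $w_j$ run over $\{\pm1\}^n$. Then $h_K(w_j)=1$, and Theorem \ref{szarek} allows $\mu=2^n/\sqrt2$. So $a_n\le\sqrt2\,(n!)^{1/n}$.

We must check that $b_n^n>2^{n/2}n!$ for $n\ge4$. For $n=4$ and $n=5$,
\[
b_4^4=\frac{81\pi^2}8>99>96,\qquad b_5^5=\Big(\frac{16}3\Big)^5\frac{15}{8\pi^2}>800>480\sqrt2 .
\]
In general, $I_n=v_n/v_{n-1}=\int_0^\pi\sin^n$ satisfies $I_n^2\ge I_nI_{n+1}=2\pi/(n+1)$. Stirling's inequalities give
\[
v_n\le\frac{(2\pi e/n)^{n/2}}{\sqrt{\pi n}},\qquad n!\le\sqrt{2\pi n}\,(n/e)^ne^{1/(12n)}.
\]
Since $b_n^n=(nI_n)^n/v_n$, we get
\[
\frac{b_n^n}{2^{n/2}n!}\ge\frac1{\sqrt2}\Big(\frac e2\Big)^{n/2}e^{-\frac12-\frac1{12n}} .
\]
The right side increases with $n$, and exceeds $1.06$ for $n=6$.

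Now let $n=3$ and $\varphi=(1+\sqrt5)/2$. Take the ten vectors
\[
(1,\pm1,\pm1),\quad(0,\varphi^{-1},\pm\varphi),\quad(\varphi^{-1},\pm\varphi,0),\quad(\pm\varphi,0,\varphi^{-1}).
\]
With their opposites, they are the vertices of a regular dodecahedron. The body $K=\{\xi:|w_j\cdot\xi|\le1\text{ for all }j\}$ is a regular icosahedron with inradius $1/\sqrt3$. So $h_K(w_j)=1$, its edge is $2/\varphi^2$, and $|K|=20/(3\varphi^4)$.

Let $g(\zeta)=\sum_j|w_j\cdot\zeta|$. The Euclidean norm attains its maximum over the polytope $\{g\le1\}$ at a vertex, and each vertex is orthogonal to two of the $w_j$. Up to the symmetries of the dodecahedron, there are two kinds of pairs of axes, with $|w_i\cdot w_j|=\sqrt5$ or $1$. They are represented by $(0,\varphi^{-1},\pm\varphi)$ and by $(1,-1,\pm1)$, whose common normals are $(1,0,0)$ and $(1,1,0)/\sqrt2$. At these two unit vectors, $g$ equals
\[
4+2\sqrt5=8.472\ldots\qquad\text{and}\qquad\frac{5+3\sqrt5}{\sqrt2}=8.278\ldots
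\]
So we can take $\mu=(5+3\sqrt5)/\sqrt2$, and Lemma \ref{crofton} gives
\[
a_3\le\frac{20\sqrt2}{5+3\sqrt5}\Big(\frac{3\varphi^4}{20}\Big)^{1/3}=2.438\ldots<2.481\ldots=\Big(\frac{48}\pi\Big)^{1/3}=b_3 .\qedhere
\]
\end{proof}

Theorem \ref{A} now follows from (\ref{weyl}), Theorem \ref{upper}, and Propositions \ref{nodal} and \ref{strict}.

\section{Possible applications}

\subsection{Widths of round spheres}

Let $p_d+1$ be the dimension of the space of restrictions to $S^n$ of polynomials of degree at most $d$. Their zero sets form a $p_d$-sweepout whose largest area is $d\,|S^{n-1}|$. On $S^2$ this is the exact value of $\omega_{p_d}$ for every $d$ (cf.\ \cite{CM}). The next corollary rules out the same formula in higher dimensions.

\begin{cor}
For $n\ge3$, the ratio $\omega_{p_d}(S^n)/(d\,|S^{n-1}|)$ converges as $d\to\infty$ to a number $\kappa_n<1$. As $n\to\infty$,
\[
\sqrt{2/\pi}-o(1)\le\sqrt n\,\kappa_n\le1+o(1).
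\]
\end{cor}

\begin{proof}
We have $p_d\sim v_n|S^n|(d/2\pi)^n$ by (\ref{cw}), and $|S^n|=2\pi v_{n-1}$. So (\ref{weyl}) gives $\kappa_n=a_n/b_n$. Apply Theorems \ref{A} and \ref{B}, and (\ref{consts}).
\end{proof}

\subsection{The exact asymptotics of $a_n$}

The two bounds of Theorem \ref{B} correspond to two shapes. At frequency $\Lambda$, the nodal set of a plane wave has area $\Lambda/\pi$ per unit volume, which is the lower bound. In high dimension, the nodal set of a Gaussian random wave has area about $\Lambda/\sqrt{2\pi}$ per unit volume, which is the upper bound. Plane waves depend on very few parameters, so we expect the upper bound to be sharp, that is, $a_n\sim\sqrt{n/e}$. We have not proved this. It would mean that in high dimension the widths are predicted by the typical nodal set, although Theorem \ref{A} shows that they are not given by the largest one.

\end{document}
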